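\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amssymb,geometry,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\title{On compactness and universal noncollapsing of $\kappa$-solutions to the Ricci flow in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Zhang \cite{Z} bounded the entropy of a noncollapsed ancient Ricci flow with nonnegative curvature operator by comparing the flow with its asymptotic shrinker. In this paper we recover the structure of the flow from that shrinker. We prove Perelman's compactness theorem for $\kappa$-solutions in all dimensions $n\le 7$, with no pinching assumption. In the same dimensions we show that every noncompact $\kappa$-solution with positive curvature operator is a steady soliton. In every dimension we prove that a $\kappa$-solution and its asymptotic shrinker have the same fundamental group. Hence, for simply connected solutions, the asymptotic entropy takes finitely many values and the noncollapsing constant is universal.

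\tableofcontents

\section{Introduction}

A \emph{$\kappa$-solution} is a complete nonflat Ricci flow $(M^n,g(t))_{t\le0}$ that has bounded nonnegative curvature operator and is $\kappa$-noncollapsed on all scales. In dimension three, Perelman proved that these flows form a compact family modulo scaling \cite[11.7]{P1}, and that $\kappa$ is universal apart from quotients of the sphere \cite[1.5]{P2}. He conjectured that the noncompact positively curved ones are steady solitons, and Brendle \cite{B1} proved this.

In higher dimensions Perelman's argument still produces limits, but it does not bound their curvature; see \cite[Chapter 20]{CCG}. The limits are \emph{generalized $\kappa$-solutions}. By this we mean complete $\kappa$-noncollapsed ancient flows with $Rm\ge0$ and $R>0$ that satisfy Hamilton's matrix Harnack inequality \cite{H2} for ancient solutions. Our main result is the following.

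\begin{theorem}\label{main}
Let $(M^n,g(t))_{t\le0}$ be a generalized $\kappa$-solution with $n\le7$. Then it has bounded curvature. Its universal cover is a product in which every factor is a Euclidean space, a compact $\kappa$-solution, or a steady gradient Ricci soliton with positive curvature operator.
\end{theorem}

\begin{corollary}\label{compact}
Let $n\le7$. Every sequence of $n$-dimensional pointed $\kappa$-solutions with $R(x_i,0)=1$ subconverges smoothly to a $\kappa$-solution.
\end{corollary}

Compactness was known under pinching conditions \cite{CZ1,B2}, and when the asymptotic shrinker is $S^{n-1}\times\R$ \cite{LZ}. For that shrinker the solutions are classified \cite{BN,Heb}. Bamler and Lai \cite{BL} identified the $\kappa$-solutions asymptotic to $S^p\times\R^m$ whose dominant mode is linear. In dimension four, the steady solitons in Haslhofer's conjecture \cite{Has} were classified by Deng \cite{D}, using work of Fang \cite{F}.

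From dimension six on, a further difficulty appears. The compact factor of the shrinker can be reducible, as it is for a product of two Bryant solitons. The central step of the paper covers this case.

\begin{theorem}\label{two}
Let $(M^n,g(t))_{t\le0}$ be a noncompact generalized $\kappa$-solution with positive curvature operator, in any dimension. Suppose that an asymptotic shrinker is locally isometric to $S^{p_1}\times\R^m$ or to $S^{p_1}\times S^{p_2}\times\R^m$. Then $(M,g(t))$ is a steady gradient Ricci soliton.
\end{theorem}

To apply this, one has to exclude quotient shrinkers. This can be done in all dimensions.

\begin{theorem}\label{pi1}
A generalized $\kappa$-solution and any of its asymptotic shrinkers have isomorphic fundamental groups.
\end{theorem}

\begin{corollary}\label{universal}
The asymptotic entropy of a $\kappa$-solution $(M^n,g(t))$ is given by
\[
\exp\bar W=\frac{\operatorname{Vol}(N)}{(4\pi e)^{\dim N/2}\,|\pi_1(M)|},
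\]
where $N$ is a simply connected compact symmetric space with $Ric=\frac12g$ and $\dim N\le n$. Moreover, there is $\kappa_0(n)>0$ such that every simply connected $n$-dimensional $\kappa$-solution is $\kappa_0(n)$-noncollapsed on all scales.
\end{corollary}

Thus, for simply connected flows, the entropy bound of \cite{Z} depends only on the dimension. We do not prove Theorem \ref{main} for $n\ge8$. The restriction on $n$ is used only to exclude shrinkers with three spherical factors or with a nonspherical factor.

Two of our tools come from dimension three. The use of the heat equation for vector fields and of the Lichnerowicz heat equation to find symmetries and soliton fields is due to Brendle \cite{B1}. Proposition \ref{tail} is modelled on the semilocal maximum principle of Bamler and Kleiner \cite{BK}. Their proof uses the Anderson--Chow estimate, which we replace by positivity. The blow-down arguments in section 5 are of the usual three-circles type.

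Section 2 collects known facts. In section 3 we prove Theorem \ref{pi1} by Morse theory for the reduced distance on space-time. Sections 4 and 5 develop the linear theory, and section 6 produces symmetries. Theorems \ref{two} and \ref{main} are proved in section 7.

\section{Preliminaries}

Throughout, $(M,g(t))_{t\le 0}$ is a generalized $\kappa$-solution and $\tau=-t$. We write $\ell$ for the reduced distance based at a fixed point $(x_0,0)$. Let $\Box=\partial_t-\Delta$, and let $D_t$ be the time derivative in Uhlenbeck's gauge. We identify symmetric two-tensors with endomorphisms, and put
\[
\cP h=D_th-\Delta h-2Rm(h),\qquad Rm(h)_{ij}=R_{ikjl}h_{kl}.
\]
We use the standard identities
\[
\cP Ric=0,\qquad \cP g=-2Ric,\qquad \cP\nabla^2f=\nabla^2\Box f,\qquad \cP\cL_Xg=\cL_{(D_t-\Delta)X}\,g .
\]
If $h\ge0$ then $Rm(h)\ge0$. So if $h\ge0$ up to time $t$ and $h(v,v)=0$ at $(x,t)$, then $\cP h(v,v)\le0$ there.

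The next three statements are due to Perelman \cite{P1}; see also \cite[section 2]{Z}. Their proofs need the Harnack inequality but no global curvature bound; see \cite[Chapter 20]{CCG}, \cite{DZ}, \cite{Ye} and \cite{ChZ}.

\begin{lemma}\label{K1}
For fixed $n$ and $\kappa$, pointed generalized $\kappa$-solutions with $R(x,0)=1$ form a compact family. Hence $|D_t^a\nabla^bRm|\le C_{a,b}R^{1+a+b/2}$.
\end{lemma}

\begin{lemma}\label{K2}
The function $\ell(\cdot,\tau)$ is proper and $\min\ell(\cdot,\tau)\le\frac n2$. Moreover,
\begin{gather}
|\nabla\ell|^2+R\le\frac{3\ell}\tau,\qquad |\partial_\tau\ell|\le\frac{2\ell}\tau,\qquad 2\partial_\tau\ell=R-|\nabla\ell|^2-\frac\ell\tau,\label{l1}\\
\tau\Box\ell\ge\ell-\frac n2 .\label{l2}
\end{gather}
The relations (\ref{l1}) hold almost everywhere, and both (\ref{l1}) and (\ref{l2}) hold in the sense of upper barriers.
\end{lemma}

\begin{proposition}\label{K3}
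Let $\tau_i\to\infty$. The flows $g_i(t)=\tau_i^{-1}g(\tau_it)$, based at minimum points of $\ell(\cdot,\tau_i)$, subconverge on $(-\infty,0)$ to a nonflat shrinker $\bar M$. The reduced distances converge locally uniformly to its potential, and the reduced volumes converge.
\end{proposition}

By Munteanu and Wang \cite{MW}, $\bar M=(N\times\R^m)/\Gamma$. Here $N$ is a simply connected compact symmetric space with $Ric=g/2\tau$, and $\Gamma$ is finite. If $z$ denotes the coordinate on $\R^m$, the limit of $\ell$ is $|z|^2/4\tau+\frac12\dim N$. We call these limits \emph{blow-downs}. In particular, on any fixed \emph{core} $\{\ell\le\Lambda\}$, as $\tau\to\infty$, the eigenvalues of $\tau Ric$ approach $\{0,\frac12\}$ and $\tau^{3/2}|\nabla Ric|\to0$.

Covers and nonflat factors of a generalized $\kappa$-solution are generalized $\kappa'$-solutions for some $\kappa'>0$. For factors, this holds because reduced volumes are multiplicative and at most $1$.

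\begin{lemma}\label{mp}
On compact time intervals in $(-\infty,0)$, the maximum principle for $\Box$ and for $\cP$ holds in the class of polynomial growth in $\ell$. If $M$ is simply connected, a parallel vector field on one time slice stays parallel, in space and time, at all later times.
\end{lemma}

\begin{proof}
Let $\phi=\exp\big((1+C(t-t_0))(1+\ell)\big)$ with $C$ large. By Lemma \ref{K2}, $\Box\phi>2R\phi$ while $C(t-t_0)\le1$. So $\phi$ and $\phi g$ are barriers on short time intervals, which proves the first assertion.

A parallel field is the gradient of a function $f$. Extend $f$ by the heat equation with bounded gradient. Local estimates give $|\nabla^2f|\le C\sqrt{1+R}$. Since $\cP\nabla^2f=0$, we get $\nabla^2f\equiv0$, and then $D_t\nabla f=\Delta\nabla f=0$.
\end{proof}

\section{The fundamental group of the asymptotic shrinker}

\begin{lemma}\label{hess}
In the sense of upper barriers, $\nabla^2\ell\le-Ric+C(n)(1+\sqrt\ell\,)\,\tau^{-1}g$.
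\end{lemma}

\begin{proof}
Let $\gamma(s)$, $0\le s\le\tau$, be a minimizing $\cL$-geodesic. Let $e(s)$ be a unit field along it with $\nabla_{\dot\gamma}e=-Ric(e)$. We use the field $\varphi e$, with $\varphi(0)=0$ and $\varphi(\tau)=1$, in the second variation formula of \cite[section 7]{P1}. The integrand is
\[
\sqrt s\,\Big(2\varphi'^2-2\frac d{ds}\big(\varphi^2Ric(e,e)\big)-\varphi^2H\Big),
\]
where $H\ge0$ is Hamilton's Harnack expression for ancient solutions. Therefore
\[
\nabla^2\ell(e,e)\le-Ric(e,e)+\frac1{2\sqrt\tau}\int_0^\tau\big(2\sqrt s\,\varphi'^2+s^{-1/2}\varphi^2Ric(e,e)\big)\,ds .
\]
Let $\varphi$ vanish on $[0,(1-\delta)\tau]$ and be linear afterwards, where $\delta=\min\{\frac12,\ell^{-1/2}\}$. On its support, (\ref{l1}) gives $R(\gamma(s))\le C\ell/\tau$. So the last term is at most $C(\delta^{-1}+\delta\ell)/\tau$.
\end{proof}

\begin{lemma}\label{rank}
There are $c>0$ and $\Lambda<\infty$ with the following property. Wherever $\ell\ge\Lambda$ and $\tau R\ge\ell/2$, the Ricci tensor has at least three eigenvalues that are at least $cR$.
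\end{lemma}

\begin{proof}
Suppose not, and rescale by $R$ at a sequence of counterexamples with $\ell\to\infty$. By (\ref{l1}), $\ell$ changes by a factor $1+o(1)$ on rescaled parabolic neighborhoods of any fixed size, both forward and backward in time. So the rescaled scalar curvature is at most $7$ on them. The limit is an eternal flow with bounded curvature, and its Ricci tensor has rank at most two at one point.

By the strong maximum principle \cite{H1}, at earlier times the universal cover of the limit is the product of $\R^{n-2}$ and a two-dimensional $\kappa$-solution. The latter is a round sphere \cite{P1,P2}, so the limit cannot be eternal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pi1}]
Fix a large $\Lambda$. By Lemma \ref{hess}, the rescaled reduced distances are locally uniformly semiconcave. So in any blow-down their gradients converge to the gradient of the potential. Hence there is $\tau_0$ such that, for $\tau>\tau_0$, the gradient of $\ell$ on $\{\Lambda-1\le\ell\le\Lambda+2\}$ is close to a nonvanishing radial field.

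Take $\tau_1>\tau_0$ far out in the sequence that defines $\bar M$. Then $\{\ell(\cdot,\tau_1)\le\Lambda\}$ is a disc bundle over $N/\Gamma$, so it is homotopy equivalent to $\bar M$.

Choose a smooth proper function $\theta\ge0$ on $(\tau_0,\infty)$ with $\tau\theta'\le1$, whose only critical point is a zero at $\tau_1$. Choose a smooth $\psi$ that vanishes on $(-\infty,\Lambda]$, has $\psi'>0$ on $(\Lambda,\infty)$, and has $\psi'=1$ on $[\Lambda+1,\infty)$. Then
\[
\Phi=\psi(\ell)+\theta(\tau)
\]
is proper on $M\times(\tau_0,\infty)$.

On any given compact set we may replace $\ell$ by its Riemannian convolution \cite{GW}, taken with respect to a fixed product metric on space-time. Up to arbitrarily small errors, this preserves Lemma \ref{hess}, the description of $\nabla\ell$ above, and the inequality $2\tau\partial_\tau\ell\le\tau R-\ell$ from (\ref{l1}). The sublevel sets of $\Phi$ at small positive values are then homotopy equivalent to $\bar M$.

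Consider a critical point with $\Phi>0$. It does not lie in $\{\ell\le\Lambda\}$, since $\theta'\ne0$ for $\tau\ne\tau_1$. It does not lie in $\{\Lambda<\ell\le\Lambda+1\}$, since $\nabla\ell\neq0$ there. So $\ell>\Lambda+1$, and $\tau\partial_\tau\ell=-\tau\theta'\ge-1$. This gives $\tau R\ge\ell-3\ge\ell/2$. By Lemmas \ref{hess} and \ref{rank}, the Hessian of $\Phi$ is negative definite on a three-dimensional subspace.

This property survives a small perturbation to a Morse function. So every larger sublevel set arises from a small one by attaching cells of dimension at least three. Every loop and every disc lies in some sublevel set, and therefore $\pi_1(\bar M)\cong\pi_1(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{universal}]
By \cite[Theorem 1.2]{Z}, $\exp\bar W$ is the asymptotic reduced volume. Computed on $\bar M$, it equals $(4\pi e)^{-\dim N/2}\operatorname{Vol}(N)/|\Gamma|$, and $|\Gamma|=|\pi_1(M)|$ by Theorem \ref{pi1}.

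There are finitely many $N$ with $\dim N\le n$. So if $M$ is simply connected, the reduced volume is at least $c(n)>0$ at every base point and every scale. Noncollapsing follows from \cite[7.3]{P1}.
\end{proof}

If $M$ is simply connected, all its blow-downs are isometric. Indeed, there are finitely many possibilities, and for large $\tau$ the flow is close to the same one at the scales $\tau$ and $2\tau$.

\section{A maximum principle for the Lichnerowicz heat equation}

Put $\varepsilon=1/(16n)$.

\begin{lemma}\label{lower}
Let $M$ be simply connected, and suppose that $Ric(e,e)>0$ at $(x,0)$. Given $B<\infty$, there are a compact domain $\Omega$, a cutoff function $0\le\zeta\le1$ in $\Omega$, and $T<\infty$ with the following property. The solution of
\[
(\cP+2\varepsilon R)S=0\ \text{ on }\Omega\times[-T,0],\qquad S|_{\partial\Omega}=0,\qquad S(-T)=\zeta R^{-1/2}Ric
\]
satisfies $S(e,e)>B$ at $(x,0)$.
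\end{lemma}

\begin{proof}
By the strong maximum principle \cite{H1}, the de Rham decomposition is independent of $t$ for $t\le t_0$, where $t_0$ is sufficiently negative. In this proof, $\ell$ is based at time $t_0$ and $\tau=t_0-t$. Let $\Lambda=16n$, $\delta=1/32$, $\chi=1-\ell/\Lambda$, and
\[
U=\tau^{1/4}\big(\chi Ric-\delta\tau^{-1}g\big).
\]
Fix a large $\tau_0$. Choose $\Omega$ to contain the cores $\{\ell\le\Lambda\}$ at all the times considered, with $\zeta=1$ on them. We have $S\ge0$. Since $R\le3\Lambda/\tau$ on the core, initially $S>\lambda U$ with $\lambda=cT^{1/4}$.

We claim that $S>\lambda U$ as long as $\tau\ge\tau_0$. At a first null vector $v$ of unit length, put $y=\tau Ric(v,v)$. Since $S\ge0$, we have $\chi y\ge\delta$, so the point lies in the core. There $2\varepsilon\tau R\le\frac18$, and (\ref{l2}) gives
\begin{align*}
\tau^{7/4}(\cP+2\varepsilon R)U(v,v)
&\le-\tfrac18(\chi y-\delta)-\delta+2\delta y-(1-\chi)y+\tfrac n{2\Lambda}y+o(1)\\
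&\le-\big(\tfrac18-2\delta-\tfrac n{2\Lambda}\big)y-\tfrac78\delta+o(1)<0 .
\end{align*}
This contradiction proves the claim.

It remains to pass from $\tau=\tau_0$ to $(x,0)$. Fix a large compact domain $\Omega_0$. Let $k\ge0$ solve the adjoint equation of $D_t-\Delta$ on $\Omega_0$, with Dirichlet boundary values and terminal value $\delta_x\,e\otimes e$. We may assume $\Omega_0\subset\Omega$. Since $(D_t-\Delta)S\ge-CS$ on $\Omega_0$,
\[
S(e,e)(x,0)\ge c\int_{\Omega_0}\langle k,S\rangle\big|_{\tau=\tau_0},
\]
with $c$ independent of $T$.

After a small change of $\tau_0$, the range of $k$ at that time is a parallel subbundle \cite{H1}. By Lemma \ref{mp}, the Euclidean factor persists up to time $0$, and $e$ is not tangent to it. So the trace of $k$ over the orthogonal complement of this factor is a positive solution of the conjugate heat equation. Hence the range of $k$ contains the tangent bundle of a nonflat irreducible factor $F$.

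The blow-downs of $F$ are nonflat. So near a minimum point of $\ell(\cdot,\tau_0)$ there is a unit field $v$ tangent to $F$ with $\tau_0Ric(v,v)\ge\frac13$, and thus $U(v,v)>0$. It follows that $S(e,e)(x,0)\ge cT^{1/4}$.
\end{proof}

For an integer $a\ge4$, define
\[
\sigma=\sqrt{1+\tau R},\qquad \Theta=(2-\sigma^{-1})\,\tau Ric+\varepsilon\sigma g,\qquad W=(1+\ell)^a\,\Theta .
\]
Thus $\varepsilon(1+\ell)^ag\le W\le C(1+\ell)^{a+1}g$.

\begin{proposition}\label{tail}
There are $a$ and $\Lambda$, depending on $n$ and $\kappa$, with the following property. Suppose that $\cP h=0$ and $h\le\tau W$ on $M\times[2t,t]$. If equality holds at $(x,t)$ on some nonzero vector $v$, then $\ell(x,t)\le\Lambda$.
\end{proposition}

\begin{proof}
Write $w=\tau(1+\ell)^a$.

\begin{claim}
There is $A$, independent of $a$, such that equality cannot occur at a point where $\tau R\ge A$ and $\ell\ge Aa^2$.
\end{claim}

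\begin{proof}[Proof of the claim]
Suppose there are counterexamples with $\tau R\to\infty$ and $\ell/a^2\to\infty$. A subscript $0$ denotes the value at the point of equality. Rescale by $R_0$, normalize $|v|=1$, and pass to a limit by Lemma \ref{K1}.

We first check that on rescaled backward parabolic neighborhoods of fixed size,
\begin{equation}\label{slow}
w\le w_0\big(1+o(\sigma_0^{-1})\big).
\end{equation}
The relative change of $\tau$ is $O(\sigma_0^{-2})$. By (\ref{l1}), the spatial change of $a\log(1+\ell)$ is $O(a\ell_0^{-1/2}\sigma_0^{-1})$. Extending a minimizing $\cL$-geodesic by a constant curve, and using $\partial_tR\ge0$, gives
\[
\ell(x,t')\le\ell_0+\tfrac12R_0(t-t')\qquad\text{for }t'\le t .
\]
So backward in time $a\log(1+\ell)$ increases by at most $O(a/\ell_0)$. This is $o(\sigma_0^{-1})$, because $\sigma_0^2\le1+3\ell_0$. Thus (\ref{slow}) holds.

The tensor $\tilde h=\sigma_0^{-1}(2\tau_0Ric-h/w_0)$ solves $\cP\tilde h=0$. In terms of the rescaled curvature, (\ref{slow}) gives
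\[
\tilde h\ge R^{-1/2}Ric-\varepsilon R^{1/2}g-o(1)g,
\]
and at the base point equality holds on $v$ up to $o(1)$. On a given compact set, put $H=\tilde h+\varepsilon R^{1/2}g+o(1)g$, where the last coefficient is a constant chosen so that $H\ge R^{-1/2}Ric$. Since $\Box R^{1/2}\ge R^{3/2}/n$, we obtain
\[
(\cP+2\varepsilon R)H\ge\frac\varepsilon{2n}R^{3/2}g,\qquad H(v,v)=Ric(v,v)+o(1)\ \text{ at the base point}.
\]

If $Ric(v,v)=0$ in the limit, the positive source and $H\ge0$ give $H(v,v)\ge c>0$, by comparison on a fixed small cylinder. This is a contradiction.

Otherwise, apply Lemma \ref{lower} with $B=2$ on the universal cover of the limit. The corresponding Dirichlet solutions on the approximating flows converge to $S$, and they lie below $H$. So $H(v,v)\ge2-o(1)$, whereas $Ric(v,v)\le1$. This is again a contradiction.
\end{proof}

Where $\tau R\le A$, Lemma \ref{K1} gives $|\tau\cP\Theta|+\sqrt\tau|\nabla\Theta|\le C(A)$. By Lemma \ref{K2},
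\begin{equation}\label{point}
\frac\tau w\cP(w\Theta)\ge\Big(a\frac{\ell-n/2}{1+\ell}-\frac{3a^2}{1+\ell}-C(A)\Big(1+\frac a{\sqrt{1+\ell}}\Big)\Big)\Theta .
\end{equation}
Choose first $a$ and then $\Lambda\ge Aa^2$, so that the right side is positive for $\ell\ge\Lambda$. Equality is then impossible at these points too.
\end{proof}

\section{Ancient solutions of the linear equations}

In sections 5 and 6, and in the proof of Theorem \ref{two}, $M$ satisfies the assumptions of that theorem. Then $M$ is diffeomorphic to $\R^n$ \cite{CG}. By Theorem \ref{pi1}, every blow-down is $\bar M=N\times\R^m$, where $m\ge1$ and $N$ is a product of $k\in\{1,2\}$ spheres $S^{p_j}$. Let $T_j$ be the tangent distribution of the $j$th sphere and $P_j$ the projection onto it. Let $\fg=\bigoplus_j\mathfrak{so}(p_j+1)$.

We treat the equations $\cP h=0$ and $(D_t-\Delta)X=0$ together, and write $u$ for a solution of either one on $M\times(-\infty,0)$. Define
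\begin{gather*}
\|h\|_\tau=\inf\{c:\ -cW\le h\le cW\text{ on }M\times[-2\tau,-\tau]\},\\
\|X\|_\tau=\sup_{M\times[-2\tau,-\tau]}(1+\ell)^{-b}|X| .
\end{gather*}
We take $b=2$ unless stated otherwise, but any $b\ge2$ is allowed. Tensors $h$ are always assumed to be $O((1+\ell)^{a-1})$ on compact time intervals, so that their norms are attained. There are $C$ and $\Lambda$ such that
\begin{gather}
\|u\|_s\le C\|u\|_\tau\qquad(\tau/2\le s\le\tau),\label{forward}\\
\|u\|_\tau\le C\frac\tau T\|u\|_T+C\sup\{|u|:\ \ell\le\Lambda,\ -2T\le t\le-\tau\}\qquad(\tau\le T).\label{core}
\end{gather}
For tensors, (\ref{core}) follows by applying Proposition \ref{tail} at a maximum of $\pm h$ relative to $\tau W$. For (\ref{forward}), argue in the same way with $\tau^{-\beta}W$. If $\beta$ is large, this is a strict supersolution on the core, by the computation (\ref{point}).

For vector fields we have $\Box|X|\le0$. The function $w=\tau(1+\ell)^b$ satisfies $\tau\Box w\ge w/2$ outside a core, and $\tau\Box w\ge-Cw$ everywhere. So both estimates follow from Lemma \ref{mp}. The same comparison allows a source term, at the cost of an error controlled by its norm.

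On $\bar M$, solutions of polynomial growth expand in eigensections of the drift Laplacian. A \emph{mode of degree $\lambda$} is a self-similar solution whose size is proportional to $\tau^\lambda$. The degrees form a discrete set. Let $\varphi_j$ denote a first spherical harmonic on $S^{p_j}$, and let $\mu_j=p_j/(2p_j-2)\in(\frac12,1]$. From the spectra of round spheres we obtain the following lists, in which time-dependent factors are omitted.

\begin{itemize}
\item The vector modes of degree at most $\frac12$ are $\partial_{z_\alpha}$, of degree $0$; $\nabla\varphi_j$, of degree $\mu_j-\frac12$; and $z_\alpha\partial_{z_\beta}$ and the fields in $\fg$, of degree $\frac12$.
\item The tensor modes of degree at most $0$ are $P_j$, of degree $-1$; $z_\alpha P_j$, of degree $-\frac12$; $\varphi_iP_j$, of degree $\mu_i-1$; and $dz_\alpha dz_\beta$ and the quadratic Hermite polynomials times $P_j$, of degree $0$.
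\end{itemize}

Let $\cE_\gamma$ be the space of ancient solutions with $\|u\|_\tau=O(\tau^\gamma)$ as $\tau\to\infty$. Let $\bar\cE_\gamma$ be the span of the modes of degree less than $\gamma$. We write $\cV_\gamma$ for $\cE_\gamma$ in the vector case and $\cH_\gamma$ in the tensor case.

\begin{proposition}\label{linear}
Suppose that $\gamma<1$ is not a degree. The following hold for all large $\tau$.
\begin{enumerate}[(a)]
\item For $u\in\cE_\gamma$ and $s\ge\tau$ we have $\|u\|_s\le C(s/\tau)^\gamma\|u\|_\tau$. Every sequence in $\cE_\gamma$ with $\|u_i\|_{\tau_i}=1$ and $\tau_i\to\infty$ has a nonzero blow-down in $\bar\cE_\gamma$. In particular $\dim\cE_\gamma\le\dim\bar\cE_\gamma$.
\item Let $U\subset\cE_{\gamma'}$, with $\gamma'<1$, be a subspace with $U\cap\cE_\gamma=0$ and with a fixed norm $|\cdot|$. Then $\|u\|_\tau\ge c\tau^\gamma|u|$ on $U$. Normalized blow-downs of elements of $U$ contain no modes of degree less than $\gamma$.
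\item In the vector case, $\dim\cE_\gamma=\dim\bar\cE_\gamma$ for $0<\gamma<\frac12+\eta_0$, where $\eta_0>0$ is small. So $\cV_\gamma$ does not depend on $b$. For small $\gamma>0$ it consists of gradients of solutions to the heat equation.
\item Let $\gamma$ be as in (c). Let $Y$ be a vector field with $\|Y\|_s=O(s^\gamma)$ and $\|(D_t-\Delta)Y\|_s\le\epsilon s^{\gamma-1}$ for $s\ge\tau$. Then there is $X\in\cV_\gamma$ with $\|X-Y\|_s\le C\epsilon s^\gamma$ for $s\ge\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\phi(s)=s^{-\gamma}\|u\|_s$. We use two observations.

First, suppose that $\phi_i\le C\phi_i(s_i)$ on $[s_i,L_is_i]$, where $s_i,L_i\to\infty$. Normalize $\|u_i\|_{s_i}=1$. By (\ref{forward}) and interior estimates there is a blow-down at the scales $s_i$, and it lies in $\bar\cE_\gamma$. It is nonzero, by (\ref{core}) with $T/s_i$ large and fixed.

Second, the same bound cannot hold on $[s_i/L_i,L_is_i]$. Otherwise the blow-down would be $O(\tau^\gamma)$ both as $\tau\to0$ and as $\tau\to\infty$, and all its modes would vanish.

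(a) Suppose that $\tau_i\to\infty$ and $\phi_i(\tau_i)=o(\sup_{s\ge\tau_i}\phi_i)$. Choose $s_i\ge\tau_i$ where $\phi_i$ is at least half this supremum. By the second observation, $s_i/\tau_i$ is bounded. The blow-down is then a nonzero element of $\bar\cE_\gamma$ that vanishes at some time, which is impossible. The remaining assertions follow from the first observation. They also show that, after rescaling, $\|\cdot\|_\tau$ is uniformly equivalent on $\cE_\gamma$ to the $L^2$ norm on $\{\ell\le n\}$ at time $-\tau$.

(b) As $\tau\to\infty$, $\max_{[1,\tau]}\phi\to\infty$ uniformly on the unit sphere of $U$. We claim that $\phi(\tau)\ge c\max_{[1,\tau]}\phi$. If not, there are counterexamples at scales $\tau_i\to\infty$, with the maxima attained at $s_i\to\infty$. By (\ref{forward}), $\tau_i/s_i\to\infty$. This contradicts the second observation. The claim gives the lower bound. It also shows that blow-downs are $O(\tau^\gamma)$ as $\tau\to0$, which excludes modes of degree less than $\gamma$.

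(c) Transplant $\bar\cE_\gamma$ to $(M,g(-T))$, cutting off at a rescaled radius that tends slowly to infinity. Solve the equation forward in time, and restrict the norms to $t\ge-T$. The estimate in (a) holds for these solutions when $\tau\le s\le T$, uniformly in $T$.

The proof is the same, with one extra case, in which $T_i/s_i$ is bounded. By (\ref{forward}) we may then take $s_i=T_i$. The blow-down has nonzero initial value in $\bar\cE_\gamma$, so it belongs to $\bar\cE_\gamma$. Hence it neither vanishes at a later time nor is $O(\tau^\gamma)$ as $\tau\to0$, and we reach the same contradiction.

Now normalize at a fixed scale and let $T\to\infty$. By (\ref{core}) no dimension is lost in the limit. For small $\gamma$, take the initial data to be the gradients of the cut-off coordinate functions.

(d) Choose $X$ so that $X-Y$ is $L^2$-orthogonal to $\cV_\gamma$ on $\{\ell\le n\}$ at time $-\tau$. If the estimate fails, argue as in (a). The source disappears in the limit. By (c), we obtain a nonzero element of $\bar\cE_\gamma$ that is orthogonal to $\bar\cE_\gamma$, a contradiction.
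\end{proof}

Write $h_X=\cL_Xg$. Interior estimates at the scale $\sqrt{\tau/(1+\ell)}$ show that $X\mapsto h_X$ maps $\cV_\gamma$ to $\cH_{\gamma-1/2}$, with $\|h_X\|_\tau\le C\tau^{-1/2}\|X\|_\tau$.

\section{Symmetry}

From now on we fix $\tau_i\to\infty$, pass to subsequences freely, and work in the rescaled flows $g_i$. We write $x_i\lesssim\tau_i^\beta$ if $x_i\le\tau_i^{\beta+o(1)}$.

Suppose that $k=2$. Patching the identifications with $\bar M$ over successive time intervals, we obtain a tensor $\Pi$ on any fixed core, for all large $\tau$. In every blow-down it converges smoothly to the projection of $\Lambda^2$ onto $T_1\wedge T_2$. The next lemma says that curvature on these planes decays quickly backward in time.

\begin{lemma}\label{mixed}
Let $k=2$. Suppose that, at a fixed time, $Rm(g_i)\ge\epsilon_i(\Pi-o(1)I)$ on a fixed nonempty open subset of $\bar M$. Then $\epsilon_i\lesssim\tau_i^{-1}$.
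\end{lemma}

\begin{proof}
We use the notation of \cite{BW}, so that $(D_t-\Delta)Rm=2(Rm^2+Rm^\#)$ and $Rm\#I=Ric\wedge I-Rm$. On $\bar M$, the projection $\Pi$ commutes with the holonomy, and so there is $c>0$ with
\[
4\tau Rm\#\Pi=2\Pi,\qquad 4\tau Rm\#I\le2\Pi+(2-c)(I-\Pi).
\]
Fix $0<\eta<c$, a small $\delta\le\eta/4c$, and $\Lambda\ge2n/\eta$. On the unscaled flow put $\chi=1-\ell/\Lambda$ and
\[
B=\lambda_0\tau_0^{1-\eta}\tau^{\eta-2}(\chi\Pi-\delta I).
\]

We show that $Rm>B$ is preserved while $\tau\ge\tau_0$, if $\lambda_0$ is small and $\tau_0$ is large. It holds trivially outside the core. At a first unit null vector $\omega$, put $y=\Pi(\omega,\omega)$. Since $(Rm-B)^\#\ge0$, we have $Rm^\#\ge2Rm\#B-B^\#$. By (\ref{l2}), a positive multiple of $(D_t-\Delta)(Rm-B)(\omega,\omega)$ is at least
\begin{align*}
&\eta(\chi y-\delta)+c\delta(1-y)+(1-\chi)y-\tfrac n{2\Lambda}y-C\lambda_0-o(1)\\
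&\qquad\ge(c-\eta)\delta-C\lambda_0-o(1)>0,
\end{align*}
which is a contradiction.

However, $Rm>B$ is false at $\tau=\tau_0$, because the curvature of $\bar M$ vanishes on $T_1\wedge T_2$. Hence an inequality $\tau Rm>\lambda(\chi\Pi-\delta I)$ at a large scale $\tau$ forces $\lambda\le C\tau^{\eta-1}$.

It remains to spread the hypothesis over the core. Suppose that it holds at time $t_1$. Let $0\le\zeta\le1$ be a nonzero solution of the Dirichlet heat equation on a large domain in $\bar M$, initially supported in the given open set. For each $\delta'>0$ and all large $i$, the tensor
\[
\epsilon_i\big(\zeta\Pi-\delta'(1+t-t_1)I\big)
\]
is a subsolution of $D_t-\Delta$ on $[t_1,t_1/2]$. So it lies below $Rm$. At time $t_1/2$, the function $\zeta$ has a positive lower bound on the core, independent of $\delta'$. Choosing $\delta'$ small gives the inequality of the previous paragraph with $\lambda\ge c\epsilon_i$. Since $\eta$ is arbitrary, the lemma follows.
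\end{proof}

\begin{proposition}\label{sym}
For large $i$, the simply connected group $G$ with Lie algebra $\fg$ acts on $M$ by isometries of every $g(t)$. These actions converge to the standard action on $\bar M$. Consequently, on larger and larger subsets of $\bar M$,
\begin{equation}\label{warp}
g_i=g_B+\sum_{j=1}^ke^{2u_j}g_{S^{p_j}},
\end{equation}
where $g_B$ is a metric on a domain in $\R^m$ and the $u_j$ are functions on that domain.
\end{proposition}

\begin{proof}
Let $\cV=\cV_{1/2+\eta}$ with $\eta>0$ small. This space does not depend on $\eta$. We write $\|\cdot\|$ for the norm $\|\cdot\|_1$ of the flow $g_i$.

\begin{claim}
Let $X_i,X_i'\in\cV$ converge to $K,K'\in\fg$, with $\|h_{X_i}\|+\|h_{X'_i}\|=O(\epsilon_i)$ and $0<\epsilon_i\to0$. Then there are $Y_i\in\cV$ converging to $[K,K']$ with $\|h_{Y_i}\|=o(\epsilon_i)$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\Delta'=\Delta+Ric$. The equation for vector fields reads $\partial_tX=\Delta'X$, and $\Delta'X=\operatorname{div}h_X-\frac12\nabla\operatorname{tr}h_X$. For solutions $X$ and $X'$,
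\[
(D_t-\Delta)[X,X']=(\delta_{h_X}\Delta')X'+[\Delta'X,X'],
\]
where $\delta_h\Delta'$ is the variation of $\Delta'$ with the metric in the direction $h$. Every term on the right is linear in $h_X$ and its derivatives.

By Proposition \ref{linear}(a) and interior estimates, the field $[X_i,X_i']$ satisfies the hypothesis of Proposition \ref{linear}(d) with $\gamma=\frac12+2\eta$, $\epsilon=C\epsilon_i$ and $b$ large. So there is $Y_i\in\cV$ with $Y_i-[X_i,X_i']=O(\epsilon_i)$ on compact sets for $t\le-1$. Since $h_{[X,X']}=\cL_Xh_{X'}-\cL_{X'}h_X$, we obtain
\[
\lim\epsilon_i^{-1}h_{Y_i}=\cL_Kh'-\cL_{K'}h+\cL_\xi g .
\]
Here $h$ and $h'$ are the limits of $\epsilon_i^{-1}h_{X_i}$ and $\epsilon_i^{-1}h_{X_i'}$, and $\xi$ is a vector field on $\bar M$. The left side, $h$ and $h'$ are sums of modes of degree at most $0$. Hence so is $\cL_\xi g$.

A Lie derivative does not change the eigenvalues of the curvature operator of $\bar M$. On the other hand, a tensor $\psi P_j$, with $\psi\ne0$ constant along the $j$th sphere, changes the eigenvalue on $\Lambda^2T_j$. So $\cL_\xi g$ is a combination of the modes $dz_\alpha dz_\beta$ and $\varphi_jP_j$. These are Lie derivatives along blow-downs of elements of $\cV$. Furthermore, $\cL_K$ and $\cL_{K'}$ annihilate all $\fg$-invariant modes. After changing $Y_i$ by $O(\epsilon_i)$, we may therefore assume that
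\[
\lim\epsilon_i^{-1}h_{Y_i}=\bar h=\varphi_1P_2+\varphi_2P_1,
\]
with $\bar h=0$ if $k=1$. If $\bar h=0$, the claim follows from Proposition \ref{linear}(a).

Suppose that $\bar h\ne0$. By the curvature formulas for warped products, the variation of $Rm$ in the direction $\bar h$, restricted to $\ker Rm$, is $s\Pi$. Here $s=c_1\varphi_1+c_2\varphi_2$ with $c_1,c_2>0$, so $s\not\equiv0$. Choose a small open set near which $|s|\ge c>0$.

Let $\omega_i$ be unit two-forms at points of this set, converging to some $\omega\in\ker Rm$. Along the flow of $Y_i$, the quantity $Rm(\omega_i,\omega_i)$ changes at the rate $\epsilon_i(s\,\Pi(\omega,\omega)+o(1))$. It must stay nonnegative when we flow for a short fixed time in either direction. Hence
\[
Rm(\omega_i,\omega_i)\ge\epsilon_i\big(c'\Pi(\omega,\omega)-o(1)\big).
\]
If the limit $\omega$ is not in $\ker Rm$, this inequality is trivial. Lemma \ref{mixed} now gives $\epsilon_i\lesssim\tau_i^{-1}$.

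Choose $\gamma_0$ with $-\frac12<\gamma_0<\min_j\mu_j-1$. Let $\cV'=\{X\in\cV:h_X\in\cH_{\gamma_0}\}$, and fix a complement $U$ of $\cV'$ in $\cV$. Write $Y_i=Y_i'+Y_i''$ with $Y_i'\in\cV'$ and $Y_i''\in U$.

By Proposition \ref{linear}(a) and (b), normalized blow-downs of $h_{Y_i'}$ and $h_{Y_i''}$ have degrees below and above $\gamma_0$ respectively. So they cannot cancel, and both tensors are $O(\epsilon_i)$. All degrees in $\bar h$ exceed $\gamma_0$, and thus $\|h_{Y_i'}\|=o(\epsilon_i)$. Finally, Proposition \ref{linear}(b) gives
\[
\|Y_i''\|\le C\tau_i^{\eta-\gamma_0}\|h_{Y_i''}\|\to0 .
\]
So $Y_i'$ has the required properties.
\end{proof}

Replace the norms by the uniformly equivalent $L^2$ norms. Let $\sigma_{1,i}\ge\sigma_{2,i}\ge\cdots$ be the singular values of $X\mapsto h_X$ on $\cV$. We may assume that the singular vectors converge to a basis $v_1,v_2,\dots$ of the blow-down of $\cV$. Let $r$ be maximal with $\fg\subset\operatorname{span}(v_r,v_{r+1},\dots)$. Then $\sigma_{r,i}\to0$.

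If $\sigma_{r,i}>0$ along a subsequence, apply the claim with $\epsilon_i=\sigma_{r,i}$. It gives $\fg=[\fg,\fg]\subset\operatorname{span}(v_{r+1},\dots)$, a contradiction. So $\sigma_{r,i}=0$. In other words, $\fg$ lies in the blow-down of the Lie algebra $\mathfrak k=\{X\in\cV:h_X=0\}$. Elements of $\mathfrak k$ are independent of time, because $\partial_tX=\Delta'X=0$.

Semisimple subalgebras are stable under small deformations of the bracket \cite{PR}. So there are homomorphisms $\fg\to\mathfrak k$ converging to the standard one, and they integrate to actions of $G$.

Embed $\bar M$ equivariantly in a Euclidean space. Average the Cheeger--Gromov maps over $G$ and project back to $\bar M$. This makes the maps equivariant. Every $G$-invariant metric on $\bar M$ has the form (\ref{warp}).
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{two}]
Let $\mathcal F$ be the space of solutions $f$ to the heat equation, modulo constants, with $\nabla f\in\cV_\eta$ for small $\eta>0$. It has dimension $m$ by Proposition \ref{linear}(c). Put
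\[
\mathcal F_0=\{f\in\mathcal F:\nabla^2f\in\cH_{-3/4}\},\qquad d=\dim\mathcal F_0 .
\]
We shall prove that $d\ge k$.

This implies the theorem. Indeed, the map $f\mapsto\nabla^2f$ is injective, since $Rm>0$. The space $\cH_{-3/4}$ contains $Ric$ and has dimension at most $k$. So $\nabla^2f=Ric$ for some $f\in\mathcal F_0$. Then $\partial_t\nabla f=\Delta'\nabla f=0$, and the flow is the soliton generated by $\nabla f$.

We use (\ref{warp}). Let $A_j=-\nabla^2_{g_B}u_j$, $A=\sum_jA_j$ and $u=\sum_ju_j$. If $k=2$, also let $Q=-\langle\nabla u_1,\nabla u_2\rangle$. The curvature operator equals $Q$ on its invariant subspace $T_1\wedge T_2$, and it is given by $A_j-du_j^2$ on $T_j\wedge TB$. So
\[
Q>0,\qquad A_j>0 .
\]
All derivatives of the $u_j$ in the base directions tend to zero on compact sets. All estimates below are on fixed compact sets, at time $-1$ unless stated otherwise. When $k=1$, the statements involving $u_2$ are to be omitted.

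\medskip\noindent\emph{Step 1. We have $Q\lesssim\tau_i^{-1}$ and $|A_1A_2|\lesssim\tau_i^{-1/2}$.}

The Ricci flow equation gives $\Box u_j=-(p_j-1)e^{-2u_j}$. By the Bochner formula, for large $i$,
\[
\Box Q=2\langle A_1,A_2\rangle+2\sum_j\big((p_j-1)e^{-2u_j}-p_j|\nabla u_j|^2\big)Q\ge2\langle A_1,A_2\rangle .
\]
Let $\epsilon_i$ be the integral of $Q+\langle A_1,A_2\rangle$ over a fixed compact space-time neighborhood of the set considered. Comparison with the Dirichlet heat kernel gives $Q\ge c\epsilon_i$ on an open set at a later time. So $\epsilon_i\lesssim\tau_i^{-1}$ by Lemma \ref{mixed}.

All derivatives of the integrand are bounded, so interpolation gives the same bound pointwise. Finally, $|A_1A_2|^2\le|A_1||A_2|\langle A_1,A_2\rangle$.

\medskip\noindent\emph{Step 2. At each point, $A$ has $d$ eigenvalues that are $\lesssim\tau_i^{-1/2}$, and the other eigenvalues are at least $\tau_i^{-o(1)}$. Moreover, there is a point $x^*$ in a fixed compact set at which $|\nabla u_j|\lesssim\tau_i^{-1/2}$ for every $j$.}

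The Lie algebra $\fg$ acts on $\cV_\eta$ by brackets. The matrices of this action tend to zero, since $[\fg,\partial_{z_\alpha}]=0$. The Casimir eigenvalues of nontrivial representations are bounded away from zero, so the action is trivial for large $i$. As $\fg=[\fg,\fg]$, every $f\in\mathcal F$ is $G$-invariant.

The eigenvalue of $\nabla^2f$ on $T_j$ is therefore $L_j(f)=\langle\nabla f,\nabla u_j\rangle$, and
\begin{equation}\label{dL}
\nabla L_j(f)=-A_j\nabla f+\nabla^2f(\nabla u_j).
\end{equation}
Let $o$ be the point $z=0$, and normalize $|\nabla f(o)|=1$. Fix a complement $U$ of $\mathcal F_0$ in $\mathcal F$. By Proposition \ref{linear}, on the unscaled flow $\|\nabla f\|_\tau=\tau^{o(1)}|f|$. The only tensor degrees not exceeding $-\frac12$ are $-1$ and $-\frac12$. So the same proposition gives the following.
\begin{itemize}
\item For $f\in\mathcal F_0$, we have $\|\nabla^2f\|\lesssim\tau_i^{-1/2}$. By (\ref{dL}), $|L_j(f)|+|A_j\nabla f|\lesssim\tau_i^{-1/2}$.
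\item For $f\in U$, we have $\|\nabla^2f\|\ge\tau_i^{-o(1)}$. The limits of $\nabla^2f/\|\nabla^2f\|$ are of the form $\sum_j\langle\xi_j,z\rangle P_j\neq0$. By (\ref{dL}), $\xi_j=-\lim A_j\nabla f/\|\nabla^2f\|$.
\end{itemize}
In the second case Step 1 gives $\xi_1\perp\xi_2$. So $|A\nabla f|$ is comparable to $\|\nabla^2f\|$. The assertion about the eigenvalues now follows from the min-max principle.

Decompose a normalized $f\in\mathcal F$ along $\mathcal F_0\oplus U$. Both components have size at most $\tau_i^{o(1)}$, and hence
\[
\langle\nabla f,\nabla u\rangle=-\langle A\nabla f(o),z\rangle+o(|A\nabla f(o)|)+O(\tau_i^{-1/2+o(1)}).
\]
Let $e_1,\dots,e_{m-d}$ be orthonormal eigenvectors of $A(o)$ for the large eigenvalues $\lambda_\alpha$. Choose $f_\alpha\in\mathcal F$ with $\nabla f_\alpha(o)=e_\alpha$. The functions $\lambda_\alpha^{-1}\langle\nabla f_\alpha,\nabla u\rangle$ converge to $-\langle e_\alpha,z\rangle$. By degree theory they have a common zero $x^*$ near $o$.

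At $x^*$, the vectors $\nabla f_\alpha$ are almost orthonormal, and they span an almost orthogonal complement to the gradients of $\mathcal F_0$. So $|\nabla u(x^*)|\lesssim\tau_i^{-1/2}$. The identity $\sum_j|\nabla u_j|^2=|\nabla u|^2+2Q$ completes Step 2.

\medskip\noindent\emph{Step 3. We have $d\ge1$.}

By a \emph{ray} we mean a geodesic $\gamma:[0,\infty)\to M$ that minimizes the distance from the orbit of its initial point. Since $M$ is noncompact, a ray starts at every point. Each tail of a ray is again a ray. The second variation formula and $Rm>0$ show that the orbits expand along a ray, that is,
\begin{equation}\label{expand}
\langle\dot\gamma,\nabla u_j\rangle>0 .
\end{equation}
Take a ray from $x^*$, and put $q=\gamma(1)$ and $e=\dot\gamma(1)$. The derivative of (\ref{expand}) is $-A_j(\dot\gamma,\dot\gamma)$. So
\[
\int_0^1A_j(\dot\gamma,\dot\gamma)\le|\nabla u_j(x^*)|\lesssim\tau_i^{-1/2}.
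\]
The integrand is uniformly Lipschitz, and $|A_j\dot\gamma|^2\le|A_j|\,A_j(\dot\gamma,\dot\gamma)$. It follows that
\begin{equation}\label{atq}
A(e,e)\lesssim\tau_i^{-1/4},\qquad|\nabla u_j(q)|\lesssim\tau_i^{-1/4}.
\end{equation}
By Step 2, $d\ge1$. This settles the case $k=1$.

\medskip\noindent\emph{Step 4. If $k=2$, then $d\ge2$.}

Suppose that $d=1$. Let $F_j\subset T_qB$ be spanned by the eigenvectors of $A_j(q)$ with eigenvalue at least $\tau_i^{-1/100}$. By Step 1 and (\ref{atq}), the spaces $F_1$, $F_2$ and $\R e$ are mutually orthogonal up to $o(1)$. They span $T_qB$. Indeed, $A\le2\tau_i^{-1/100}$ on $(F_1+F_2)^\perp$, so this space has dimension at most one by Step 2.

Let $\rho=\tau_i^{-1/8}$ and
\[
D=\{\exp_q(v_1+v_2):\ v_j\in F_j,\ |v_j|\le\rho\}.
\]
By Taylor's formula, (\ref{atq}) and Step 1, on $D$ we have
\begin{equation}\label{taylor}
\nabla u_j=-A_j(q)v_j+O(\tau_i^{-1/4+o(1)}).
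\end{equation}
When $|v_j|=\rho$, the main term has length at least $\tau_i^{-1/8-1/100}$, so it dominates the error.

For $x\in D$, let $\gamma_x$ be a limit of shortest geodesics in $M/G$ from $x$ to $\gamma(s)$, as $s\to\infty$. It lifts to a ray. The triangle inequality gives $\operatorname{dist}(x^*,\gamma_x(1))\ge2-3\rho$. Since the base converges to $\R^m$, this forces $\dot\gamma_x(0)=e+o(1)$.

The inequalities (\ref{expand}) are open and convex conditions. So a partition of unity yields a continuous unit field $\nu=e+o(1)$ on $D$ with $\langle\nu,\nabla u_j\rangle>0$ for $j=1,2$.

Choose a continuous orthogonal splitting $TB=\R\nu\oplus F_1'\oplus F_2'$ over $D$, with $F_j'$ close to the parallel translate of $F_j$. Consider the section whose $j$th component is the projection of $\nabla u_j$ to $F_j'$. By (\ref{taylor}), on $\partial D$ it is homotopic through nonvanishing sections to $(-A_1v_1,-A_2v_2)$. Hence it has a zero. At that point $\nabla u_1\perp F_1'$ and $\nabla u_2\perp F_2'$, and so
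\[
-Q=\langle\nabla u_1,\nabla u_2\rangle=\langle\nu,\nabla u_1\rangle\langle\nu,\nabla u_2\rangle>0 .
\]
This contradicts $Q>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $M$ is simply connected, and we use induction on $n$. The compact case is clear.

Suppose that some time slice is reducible. By the strong maximum principle \cite{H1}, the flow is a product at all earlier times. Let $t^*$ be the last time up to which it is this product. By induction, the factors have bounded curvature up to $t^*$. If $t^*<0$, the estimate $|\partial_tR|\le CR^2$ keeps the curvature bounded slightly longer. Uniqueness \cite{CZ2} then extends the product, which is a contradiction. So $t^*=0$, and the theorem follows by induction.

Now let $M$ be noncompact, with every time slice irreducible. The soul of $M$ splits off isometrically \cite[Theorem 2]{CW}. So it is a point, and $M$ is diffeomorphic to $\R^n$. By Theorem \ref{pi1}, $\bar M=N\times\R^m$ with $m\ge1$.

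The manifold is not Einstein, by Myers' theorem. So by Berger's theorem its holonomy is $SO(n)$ or $U(n/2)$. In the second case the flow is K\"ahler at all earlier times. The K\"ahler forms converge to a K\"ahler form on $\bar M$, whose restriction to $N$ is not exact. This is impossible, since every closed two-form on $M$ is exact. So the holonomy is $SO(n)$ at all times, and $Rm>0$ by the strong maximum principle.

Suppose that $m=1$. Let $\beta_i$ be the supremum of the Busemann functions of the geodesic rays from the base point in $(M,g_i(-1))$. It is convex and proper, and its positive level sets are topological spheres \cite{CG}. The limit of the $\beta_i$ is convex on $N\times\R$, so it depends only on $z$. After a reflection, it equals $z$ for $z\ge0$. By convexity, $\beta_i$ is strictly increasing in $z$ near $z=1$. So $\{\beta_i=1\}$ has a component that is a graph over $N$. Therefore $N$ is homeomorphic to a sphere, and $N$ is round.

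Suppose that $m\ge2$. Then $\dim N\le5$. The only irreducible simply connected compact symmetric spaces of these dimensions, other than spheres, are $\mathbb{CP}^2$ and $SU(3)/SO(3)$. Neither is spin. The product of $N$ with a ball embeds as an open subset of $\R^n$, so $N$ is spin. Hence $N$ is a sphere or a product of two spheres.

In both cases Theorem \ref{two} shows that the flow is a steady gradient soliton. The function $R+|\nabla f|^2$ is constant on a time slice, and all time slices are isometric. So the curvature is bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
By \cite{H2}, every $\kappa$-solution is a generalized $\kappa$-solution. Lemma \ref{K1} provides a limit, and Theorem \ref{main} shows that it has bounded curvature.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} R. Bamler and B. Kleiner, Uniqueness and stability of Ricci flow through singularities, Acta Math. 228 (2022).
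\bibitem{BL} R. Bamler and Y. Lai, Cylindrical Ricci flows and the PDE--ODI principle, arXiv:2611.29246.
\bibitem{BW} C. B\"ohm and B. Wilking, Manifolds with positive curvature operators are space forms, Ann. of Math. 167 (2008).
\bibitem{B2} S. Brendle, Ricci flow with surgery in higher dimensions, Ann. of Math. 187 (2018).
\bibitem{B1} S. Brendle, Ancient solutions to the Ricci flow in dimension 3, Acta Math. 225 (2020).
\bibitem{BN} S. Brendle and K. Naff, Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions, Geom. Topol. 27 (2023).
\bibitem{CW} E. Cabezas-Rivas and B. Wilking, How to produce a Ricci flow via Cheeger--Gromoll exhaustion, arXiv:1107.0606.
\bibitem{CG} J. Cheeger and D. Gromoll, On the structure of complete manifolds of nonnegative curvature, Ann. of Math. 96 (1972).
\bibitem{CZ1} B.-L. Chen and X.-P. Zhu, Ricci flow with surgery on four-manifolds with positive isotropic curvature, J. Differential Geom. 74 (2006).
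\bibitem{CZ2} B.-L. Chen and X.-P. Zhu, Uniqueness of the Ricci flow on complete noncompact manifolds, J. Differential Geom. 74 (2006).
\bibitem{ChZ} L. Cheng and Y. Zhang, Perelman-type no breather theorem for noncompact Ricci flows, Trans. Amer. Math. Soc. 374 (2021).
\bibitem{CCG} B. Chow et al., \emph{The Ricci flow: techniques and applications, Part III}, Amer. Math. Soc., 2010.
\bibitem{D} Y. Deng, Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature, arXiv:2611.39905.
\bibitem{DZ} Y. Deng and X. Zhu, Asymptotic behavior of positively curved steady Ricci solitons, arXiv:1507.04802.
\bibitem{F} H. Fang, $O(3)$-symmetry of four-dimensional steady Ricci solitons, arXiv:2610.36563.
\bibitem{GW} R. Greene and H. Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
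\bibitem{H1} R. Hamilton, Four-manifolds with positive curvature operator, J. Differential Geom. 24 (1986).
\bibitem{H2} R. Hamilton, The Harnack estimate for the Ricci flow, J. Differential Geom. 37 (1993).
\bibitem{Has} R. Haslhofer, On $\kappa$-solutions and canonical neighborhoods in 4d Ricci flow, J. Reine Angew. Math. 811 (2024).
\bibitem{Heb} A. G. Hebbar, $\kappa$-solutions with the round cylinder as an asymptotic shrinker, arXiv:2605.14905.
\bibitem{LZ} X. Li and Y. Zhang, Ancient solutions to the Ricci flow in higher dimensions, arXiv:1812.04156.
\bibitem{MW} O. Munteanu and J. Wang, Positively curved shrinking Ricci solitons are compact, J. Differential Geom. 106 (2017).
\bibitem{PR} S. Page and R. W. Richardson, Stable subalgebras of Lie algebras and associative algebras, Trans. Amer. Math. Soc. 127 (1967).
\bibitem{P1} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
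\bibitem{P2} G. Perelman, Ricci flow with surgery on three-manifolds, arXiv:math/0303109.
\bibitem{Ye} R. Ye, On the $l$-function and the reduced volume of Perelman I, II, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{Z} Y. Zhang, On equivalence between noncollapsing and bounded entropy for ancient solutions to the Ricci flow, arXiv:1705.07240.
\end{thebibliography}

\end{document}
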